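\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{propo}{Proposition}[section]
\newtheorem{theor}[propo]{Theorem}
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{corol}[propo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[propo]{Definition}
\newtheorem{examp}[propo]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\Sh}{\mathrm{Sh}}
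\newcommand{\pr}{\mathrm{pr}}
\newcommand{\HH}{\mathrm{HH}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}

\title{Drinfel'd doubles and symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be the Drinfel'd double of the bosonization of a finite-dimensional
complex Nichols algebra over a finite abelian group. We prove that the
cohomology ring of $D$ is the coordinate ring of a conical symplectic
singularity, and that the Yoneda algebra of the principal block is a
noncommutative crepant resolution of it. The support variety of each simple
module is irreducible, and its dimension is twice the order of vanishing of a
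Shapovalov determinant. The proof combines Schur relations for deformed Verma
modules with polarized Hodge modules.
\end{abstract}

\maketitle

\section{Introduction}

We study the cohomology of the Drinfel'd doubles $D$ of finite-dimensional
complex Nichols algebras of diagonal type. These are the finite-dimensional
versions of the Hopf algebras $U(\chi)$ of Heckenberger and Yamane \cite{HY}.
They include small quantum groups, small quantum supergroups, and the doubles
of the exceptional Nichols algebras in Heckenberger's classification
\cite{H}.

For small quantum groups at roots of $1$ of large odd order, the cohomology
ring is the coordinate ring of the nilpotent cone, and much of their
representation theory is governed by this variety. The main concern of this
paper is what replaces the nilpotent cone for a general $\chi$. We prove that
$H^*(D,\CC)$ is always the coordinate ring of a conical symplectic
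singularity. In particular it is a normal Gorenstein domain concentrated in
even degrees. The Yoneda algebra of the principal block is a noncommutative
crepant resolution of this singularity, and takes the place of the Springer
resolution. The dimensions are read off from the Shapovalov determinant. If
$\nu(\la)$ of its factors vanish at the weight $\la$, then the support
variety of the simple module $L(\la)$ is irreducible of dimension
$2\nu(\la)$. The classification of Nichols algebras is not used.

Our tool is a one-parameter deformation of $D$ which is generically
semisimple. Its Schur elements agree with the top Shapovalov determinants up to
units, and we use their leading coefficients twice. First, we compare the
Schur relations with the positivity of polarizations of Hodge modules. This
shows that the phases of the leading coefficients alternate along the Jantzen
filtration of a Verma module, which forces the Yoneda algebra to be
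homologically homogeneous. Second, the quantum Casimir element defines a
Poisson bracket on $H^*(D,\CC)$. We prove that it is nondegenerate by showing
that its Pfaffian cannot vanish unless these leading coefficients do.

The cohomology of small quantum groups was computed by Ginzburg and Kumar
\cite{GK} for odd orders above the Coxeter number, and by Bendel, Nakano,
Parshall and Pillen \cite{BNPP} for most smaller odd orders. Drupieski, Nakano
and Parshall \cite{DNP} found the support varieties of the simple modules for
large orders. The link with the Springer resolution is due to Arkhipov,
Bezrukavnikov and Ginzburg \cite{ABG}. For more general $\chi$, work has
centered on finite generation, see \cite{MPSW} and \cite{AAPW}; the latter
paper treats Cartan type, super type and other parametric families. Vay
\cite{Vay} proved a linkage principle for all $D$. That the cohomology should
be symplectic is suggested by topological field theory, see \cite{CDGG}. As far
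as we know, neither reducedness nor the Krull dimension of $H^*(D,\CC)$ was
known in general. We do not identify the singularity type by type, and we do
not construct a commutative resolution.

Several ideas are borrowed. The passage to configuration spaces goes back to
Bezrukavnikov, Finkelberg and Schechtman \cite{BFS}. We use the version of
Kapranov and Schechtman \cite{KS}, whose weight filtrations are also studied by
Ma \cite{Ma}. The Hodge theory of Jantzen filtrations is due to Beilinson and
Bernstein \cite{BB} and to Davis and Vilonen \cite{DV}. Parity arguments in
highest weight categories come from Cline, Parshall and Scott \cite{CPS}, and
their use for growth rates from \cite{DNP}. As intermediate steps we need
Koszulity, known for small quantum groups of large order from \cite{AJS}, and
finite generation. We prove both in the generality required.

The paper is organized as follows. Sect.~\ref{sec:pre} fixes notation and
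quotes what we need from \cite{HY} and from ring theory. In
Sect.~\ref{sec:Verma} we deform Verma modules and introduce the Schur elements.
Sect.~\ref{sec:perv} attaches perverse sheaves to modules, and
Sect.~\ref{sec:sign} contains the sign rule, Thm.~\ref{th:sign}. In
Sect.~\ref{sec:Yoneda} we study the Yoneda algebra and determine the dimensions
of the support varieties, see Thm.~\ref{th:supp}. Our main result,
Thm.~\ref{th:main}, is proved in Sect.~\ref{sec:coh}. In Sect.~\ref{sec:Uq} we
specialize to quantum groups and supergroups. The Hodge theory is collected in
the Appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Drinfel'd doubles}

We work over $\CC$. Fix a non-empty finite set $I$, a finite abelian group
$\Gamma$, elements $L_i\in\Gamma$ and characters $K_i\in\widehat\Gamma$ for
$i\in I$. Let $\chi$ be the bicharacter on $\ZZ^I$ with
$\chi(\al_i,\al_j)=K_i(L_j)$. Let $V$ be the Yetter--Drinfel'd module with
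basis $(F_i)_{i\in I}$, where $F_i$ has degree $L_i$ and $\Gamma$ acts on it
through $K_i$. \emph{We assume throughout that the Nichols algebra $B$ of $V$
is finite-dimensional.} Let $D$ be the Drinfel'd double of $B\#\CC\Gamma$.

As an algebra, $D$ is $U(\chi)$ from \cite[Sect.\,3]{HY}, with the torus
replaced by $G=\widehat\Gamma\times\Gamma$. It is generated by $G$ and elements
$E_i,F_i$, and
\begin{equation}\label{eq:EF}
 E_iF_j-F_jE_i=\delta_{ij}(K_i-L_i).
\end{equation}
The $E_i$ generate a Nichols algebra $B'$, and $D=B\ot\CC G\ot B'$. Both $BG$
and $B'G$ are Hopf subalgebras. There is an antiautomorphism $\Omega$ which
fixes $G$ and exchanges $E_i$ and $F_i$. We give $F_i$ the $\ZZ^I$-degree
$\al_i$ and the $\ZZ$-degree $1$, and $E_i$ the opposite degrees. The word
\emph{graded} refers to $\ZZ$ unless stated otherwise. Let $\cC$ be the
category of finite-dimensional graded $D$-modules, and let $X[d]$ be $X$ with
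all degrees raised by $d$.

A \emph{weight} is a character of $G$. We write $\one$ for the trivial weight,
and $\pr_\la\in\CC G$ for the idempotent of $\la$. Let
$M(\la)=D\ot_{B'G}\la$ be the Verma module, generated in degree $0$, and
$L(\la)$ its simple quotient. Let $X^\vee$ be the dual of $X$ twisted by
$\Omega$, with $(X^\vee)_d=(X_d)^*$. Then $L(\la)^\vee\simeq L(\la)$, and we put
$M^\vee(\la)=M(\la)^\vee$. The socle of $B$ is its one-dimensional top
component $B_{d_0}$. Hence every non-zero submodule of $M(\la)$ contains the
line $M(\la)_{d_0}$, and $M^\vee(\la)$ is generated in degree $d_0$.

Let $H_j(X)=\Tor^B_j(\CC,X)$ and $H^j(X)=\Ext^j_{B'}(\CC,X)$. With subscripts
denoting weight and degree, for $X\in\cC$ we have
\[
 \Ext^j_\cC(X,M^\vee(\mu)[d])=H_j(X)_{\mu,d}^*,\qquad
 \Ext^j_\cC(M(\mu)[d],X)=H^j(X)_{\mu,d}.
\]
In particular, $H_j(L(\la))_{\mu,d}$ and $H^j(L(\la))_{\mu,d}$ have the same
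dimension.

\subsection{Roots and the Shapovalov determinant}

Let $\beta_1,\dots,\beta_l$ be the positive roots of $\chi$, ordered by a
reduced decomposition of the longest element of the Weyl groupoid. Let
$b(\beta)\ge2$ be the order of $\chi(\beta,\beta)$, and let $\rho$ be the
character of $\ZZ^I$ with $\rho(\al_i)=\chi(\al_i,\al_i)$. We use the following
results of \cite{HY}. The first two hold for $B'$ as well.
\begin{enumerate}
\item[(R1)] \cite[Sect.\,4]{HY} For each $k$ there are a double $D'$ of the
same kind, an index $i$, an element $w\in\mathrm{Aut}(\ZZ^I)$, and an isomorphism
of augmented algebras $D'\to D$ acting on degrees by $w$, such that
$w(\al_i)=\beta_k$ and $w^{-1}(\beta_j)$ is positive for $j\ge k$. The image
$F_{\beta_k}$ of $F_i$ lies in $B$.
\item[(R2)] \cite[Thms.\,4.8, 4.9]{HY} The monomials
$F_{\beta_1}^{m_1}\cdots F_{\beta_l}^{m_l}$ with $0\le m_k<b(\beta_k)$ form a
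basis of $B$. The lexicographic order on exponents defines an algebra
filtration. In $\gr B$ the $F_\beta$ commute up to scalars, and the only other
relations are $F_\beta^{b(\beta)}=0$.
\item[(R3)] \cite[Thm.\,6.8]{HY} In each degree the Shapovalov determinant is,
up to a non-zero constant, a product of factors
\[
 \rho(\beta)K_\beta-\chi(\beta,\beta)^tL_\beta,\qquad
 \beta>0,\quad 1\le t<b(\beta).
\]
In the top degree each factor occurs exactly once.
\end{enumerate}

\begin{defin}
For a weight $\la$, let $\nu(\la)$ be the number of positive roots $\beta$ such
that $\rho(\beta)\la(K_\beta L_\beta^{-1})=\chi(\beta,\beta)^t$ for some $t$
with $1\le t<b(\beta)$.
\end{defin}

\subsection{Cohomology and singularities}

Let $Z=H^*(D,\CC)$. By tensoring, $Z$ acts on all $\Ext^*_D(X,Y)$, and the
action graded-commutes with Yoneda products. The \emph{support variety} of $X$
is the closed subset of $\Spec Z$ defined by the annihilator of
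$\Ext_D^*(X,X)$.

A normal variety is a \emph{symplectic singularity} \cite{Bea} if its smooth
locus carries a symplectic form which extends to a regular $2$-form on a
resolution. The extension is automatic if the singularities are rational and
Gorenstein \cite{Na1}, \cite{KeS}. It is \emph{conical} if the coordinate ring
is positively graded and the form is homogeneous of positive degree. A
\emph{noncommutative crepant resolution} \cite{VdB} of a normal Gorenstein
domain is the endomorphism ring of a non-zero reflexive module, provided that
this ring is maximal Cohen--Macaulay and has finite global dimension.

\begin{theor}[\cite{BH}, \cite{SVdB}]\label{th:BH}
Let $\cE$ be a complex algebra which is a finite module over a finitely
generated central subalgebra. Assume that all simple $\cE$-modules have the
same finite projective dimension. Then $\cE$ is a finite product of prime
rings, whose centers are normal domains with rational singularities.
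\end{theor}

\section{Verma modules and Schur elements}\label{sec:Verma}

Let $\OO=\CC[[h]]$, $\KK=\CC((h))$ and $z=e^h$. Let $A$ be the $\OO$-algebra
obtained by replacing $L_i$ with $zL_i$ in Eq.~\eqref{eq:EF}. It is graded, has
a triangular decomposition, carries $\Omega$, and satisfies $A/hA=D$. Let
$\widetilde\Gamma=\Gamma\times\langle z\rangle$, where $z$ has infinite order
and acts trivially on $V$, and give $F_i$ the degree $zL_i$. Then graded
$A$-modules are the Yetter--Drinfel'd modules over $B\#\CC\widetilde\Gamma$ with
coefficients in $\OO$ on which $z$ acts by $e^h$. The grading is the degree in
$z$. A \emph{lattice} is a graded $A$-module which is free of finite rank over
$\OO$.

The Verma module $M_\OO(\la)$ and its dual $M^\vee_\OO(\la)$ are lattices. The
Shapovalov form gives a homomorphism $\Sh_\la:M_\OO(\la)\to M^\vee_\OO(\la)$
which is the identity in degree $0$. By (R3) it is injective, and in degree
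$d_0$ it vanishes to order $\nu(\la)$. The Jantzen filtrations are
\begin{align*}
 J^jM(\la)&=\{m\bmod h\mid \Sh_\la(m)\in h^jM^\vee_\OO(\la)\},\\
 J_jM^\vee(\la)&=\{w\bmod h\mid h^jw\in \Sh_\la(M_\OO(\la))\}.
\end{align*}
Thus $J_jM^\vee(\la)$ is the annihilator of $J^{j+1}M(\la)$, and
$h^{-j}\Sh_\la$ induces isomorphisms
$g_j:\gr^jM(\la)\to\gr_jM^\vee(\la)$. The last non-zero term of the filtration
is $J^{\nu(\la)}M(\la)$. Let $X^*$ denote the dual taken with the antipode.

\begin{lemma}\label{le:dual}
There is a permutation $\la\mapsto\la^\#$ of the weights such that
$M(\la)^*\simeq M(\la^\#)[-d_0]$. Under this isomorphism, $J^jM(\la^\#)$ is the
annihilator of $J^{\nu(\la)+1-j}M(\la)$. In particular,
$\nu(\la^\#)=\nu(\la)$.
\end{lemma}

\begin{proof}
The $\OO$-dual of a lattice is a lattice after the substitution $h\mapsto-h$.
Every non-zero submodule of $M(\la)$ contains the top degree. Hence
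$M_\OO(\la)^*$ is generated by its lowest degree, and by rank it is a Verma
module $M_\OO(\la^\#)[-d_0]$. Dually,
$M^\vee_\OO(\la)^*\simeq M^\vee_\OO(\la^\#)[-d_0]$. The map
$h^{\nu(\la)}\Sh_\la^{-1}:M^\vee_\OO(\la)\to M_\OO(\la)$ is bijective in degree
$d_0$, so its transpose is a unit multiple of $\Sh_{\la^\#}$. The claim follows
by choosing bases in which $\Sh_\la$ is diagonal.
\end{proof}

\begin{lemma}\label{le:Cas}
There is a natural endomorphism $\tau$ of the identity functor on lattices
which acts on $M_\OO(\mu)[d]$ by $hd$. Modulo $h$ it is given by a central
nilpotent element $\tau_0\in D$.
\end{lemma}

\begin{proof}
Consider the Drinfel'd isomorphism $X\to X^{**}$ of Yetter--Drinfel'd modules.
The square of the antipode rescales each $F_i$ by a root of $1$ of order
dividing $r=|\Gamma|$. Hence the $r$-th iterate is a natural automorphism
$\theta$ of $X$. On the generator of $M_\OO(\mu)[d]$, which has degree $gz^d$
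for some $g\in\Gamma$, it acts by $(gz^d)^{\pm r}=e^{\pm rhd}$, with a sign
depending only on conventions. Modulo $h$ it is the $r$-th power of the
Drinfel'd element of $D$, or of its inverse, and it acts trivially on simple
modules. So $\tau=\pm r^{-1}\log\theta$ is defined and has the required
properties.
\end{proof}

The double $D$ is unimodular and the square of its antipode is inner
\cite{Ra}. Hence $D$ has a symmetrizing form $t_0$ \cite{OS}. It is the
translate of an integral by the Drinfel'd element, so it has degree $0$. Lift
it to an $\OO$-linear form $t$ of degree $0$ on $A$, and choose homogeneous
bases $(b_i)$, $(b^i)$ of $A$ with $t(b^ib_j)=\delta_{ij}$. The modules
$M_\KK(\la)=M_\OO(\la)\ot\KK$ are absolutely simple and pairwise
non-isomorphic, so $A\ot\KK=\prod_\la\End M_\KK(\la)$ by dimension.

\begin{lemma}\label{le:Schur}
There are $c_\la\in\OO$ of order $\nu(\la)$, and $\OO$-linear automorphisms
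$\Theta_\la\equiv1\bmod h$ of $M_\OO(\la)$ which have degree $0$ and fix the
generator, such that
\begin{gather}
 t(a)=\sum_\la c_\la^{-1}\tr\big(\Theta_\la^{-1}a\mid M_\KK(\la)\big),
 \label{eq:t}\\
 \sum_i u'(b^iw)\,b_iu=c_\la\,u'(\Sh_\la\Theta_\la u)\,\Sh_\la^{-1}w
 \label{eq:Schur}
\end{gather}
for all $a\in A$, $u\in M_\OO(\la)$, $w\in M^\vee_\OO(\la)$ and all linear forms
$u'$ on $M^\vee_\OO(\la)$.
\end{lemma}

\begin{proof}
Write $t=\sum_\la\tr(\Xi_\la\,\cdot)$ with $\Xi_\la$ invertible of degree $0$.
Define the automorphism $\sigma$ of $A$ by $t(xa)=t(\sigma(a)x)$. Then
$\sigma\equiv1\bmod h$ and $\Xi_\la^{-1}a=\sigma(a)\Xi_\la^{-1}$. Let $v$ be the
generator of $M_\OO(\la)$, define $c_\la$ by $\Xi_\la^{-1}v=c_\la v$, and put
$\Theta_\la=c_\la^{-1}\Xi_\la^{-1}$. Then $\Theta_\la(av)=\sigma(a)v$, so
$\Theta_\la$ is as claimed and Eq.~\eqref{eq:t} holds. A computation with matrix
units gives $\sum_ib_i\xi b^i=\tr(\Xi_\la^{-1}\xi)$ for
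$\xi\in\End M_\KK(\la)$. This is Eq.~\eqref{eq:Schur}.

Take $u=v$, and let $u'$ be the coordinate in degree $0$. Then
Eq.~\eqref{eq:Schur} shows that $c_\la\Sh_\la^{-1}$ maps $M^\vee_\OO(\la)$ into
$M_\OO(\la)$. Modulo $h$ it sends a non-zero $w\in M^\vee(\la)_{d_0}$ to $yv$,
where $y\in D$ is determined by $t_0(ay)=u'(aw)$ for all $a$. The element $y$ is
non-zero of degree $d_0$, so it lies in $B_{d_0}\CC G$. By symmetry of $t_0$ it
satisfies $y=y\,\pr_\la$. Thus $yv\ne0$, and $c_\la$ has order $\nu(\la)$.
\end{proof}

\begin{defin}
Let $p(\la)$ be the class of the leading term of $c_\la$ in
$\CC^\times h^\ZZ/\mathbb{R}_{>0}$. Note that $p(\la)$ determines $\nu(\la)$.
\end{defin}

\section{Verma modules and perverse sheaves}\label{sec:perv}

Let $P_n$ be the affine space of monic polynomials of degree $n$ in $x$. Let
$P_{n,k}$ be the subspace of multiples of $x^k$, with $P_{n,n+1}=\emptyset$. Let
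$\iota_k$ be the inclusion of $P^\circ_{n,k}=P_{n,k}\setminus P_{n,k+1}$ in
$P_n$, and $i$ the inclusion of the point $x^n$. On $P_{n,k}$, the coefficient
$f_k$ of $x^k$ is an equation of $P_{n,k+1}$.

\begin{theor}[{\cite[Thms.\,3.3.1, 3.3.3, Sect.\,4]{KS}}]\label{th:KS}
Let $\cV$ be the category of finite-dimensional Yetter--Drinfel'd modules over
a group. To each graded bialgebra $C$ in $\cV$ with $C_0=\CC$ one can attach,
functorially, $\cV$-valued perverse sheaves $\cL_n(C)$ on $P_n$, constructible
for the stratification by multiplicities of roots, with these properties.
\begin{enumerate}
\item Near $\prod_a(x-x_a)^{n_a}$, where the $x_a$ are distinct, $\cL_n(C)$ is
naturally the external product of the $\cL_{n_a}(C)$. Moving the $x_a$ acts
through the braiding.
\item The stalk and the costalk at $x^n$ are the degree $n$ parts of the bar
and the cobar complex of $C$.
\item $\cL_n(C)$ is represented by a complex of sheaves whose stalks are,
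functorially in $C$, finite sums of products $C_{n_1}\ot\dots\ot C_{n_r}$ with
$\sum n_a=n$.
\item If $C$ is a Nichols algebra, then $\cL_n(C)$ is the intermediate
extension of its restriction to the open stratum.
\end{enumerate}
\end{theor}

We need a version for modules. Fix an integer $m$. It is tacitly taken larger
than all values of $n$ which occur in a given argument.

\begin{propo}\label{pr:F}
For $n<m$ there is an exact linear functor $\cF_n$ from finite-dimensional
graded $A$-modules in degrees $\ge0$ to perverse sheaves on $P_n$ with an
action of $G$. It has the following properties.
\begin{enumerate}
\item $H^{-j}(i^*\cF_nX)=H_j(X)_n$ and $H^j(i^!\cF_nX)=H^j(X)_n$, naturally in
$X$.
\item Near $x^k\prod_a(x-x_a)^{n_a}$, where the $x_a$ are distinct and non-zero,
$\cF_nX$ is naturally the external product of $\cF_kX$ and the $\cL_{n_a}(B)$.
\item If $X_d\ne0$ for some $d\le n$, then $\cF_nX\ne0$.
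\item Let $k\le n$. For each weight $\mu$ there is a perverse sheaf $\cI$ on
$P^\circ_{n,k}$, the intermediate extension of a local system with finite
monodromy, such that $\cF_n$ turns $\Sh_\mu[k]\bmod h^r$ into the canonical map
\[
 \iota_{k!}(\cI\ot\cK_r)\to\iota_{k*}(\cI\ot\cK_r),
\]
compatibly for all $r$. Here $\cK_r$ is the pull-back under $f_k$ of the rank
one $\OO/h^r$-local system on $\CC^\times$ with monodromy $z^{\pm1}$. The sign
does not depend on $k$ or $\mu$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $\cV$ belong to the group $\widetilde\Gamma\times\langle y\rangle$, where
$y$ acts trivially on all our objects. Give $B$ the $y$-degree $0$ and $X$ the
$y$-degree $1$. Then $X$ is a Yetter--Drinfel'd module over $B$ in $\cV$. Let
$C=T(X)\#B$, graded by the $z$-degree plus $m$ times the $y$-degree. Let $\cF$
be the part of $y$-degree $1$ of $\cL_{m+n}(C)$. It is exact and linear in $X$
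by Thm.~\ref{th:KS}(3). By Thm.~\ref{th:KS}(1) it is supported on the
polynomials having a root of multiplicity at least $m$. Since $n<m$, this root
is unique. Translating it to $0$ identifies the support with a subset of
$\CC\times P_n$, compatibly with the strata. Hence $\cF$ is the shifted
pull-back of a perverse sheaf $\cF_nX$ on $P_n$, and (2) holds.

The part of $y$-degree $1$ of $C$ is $X\ot B$, which is free as a right module
and cofree as a right comodule over $B$. So the parts of $y$-degree $1$ of the
bar and cobar complexes of $C$ compute $H_*(X)$ and $H^*(X)$, shifted by one.
This shift cancels against the factor $\CC$, which gives (1). For (3), let $d$
be the lowest degree of $X$. By (1) and (2), the stalk at a general point of
$P_{n,d}$ is $X_d\ot V^{\ot(n-d)}$.

The homology $H_*$ of $M_\OO(\mu)[k]/h^r$ is concentrated in degree $k$. By (1)
and (2), its sheaf is the extension by zero from $P^\circ_{n,k}$. Dually, the
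sheaf of $M^\vee_\OO(\mu)[k]/h^r$ is the direct image. On $P^\circ_{n,k}$ the map
$\Sh_\mu$ identifies the two. By (2) and Thm.~\ref{th:KS}(4), the restriction is
the intermediate extension of a local system with fibre
$\mu\ot V^{\ot(n-k)}\ot\OO/h^r$. Up to signs its monodromy is given by the
braiding. For $z=1$ the braiding matrices are monomial, with roots of $1$ as
entries. In general there is an extra factor $z^{\pm1}$ for each turn of a root
around $0$. This proves (4).
\end{proof}

We declare the monomial bases to be orthonormal. Then $\cI$ is a polarized Hodge
module, and we write $w$ for its weight. Since $\cF_n$ is exact, it takes the
Jantzen filtration of $M(\mu)[k]$ to the one of $\iota_{k!}\cI$. By (H4) in the
Appendix,
\begin{equation}\label{eq:JW}
 \cF_n(J^jM(\mu)[k])=W_{w-j}\,\iota_{k!}\cI .
\end{equation}

\begin{lemma}\label{le:shift}
Let $k\ge1$ and $\varphi\in\Hom_\cC(M(\mu)[k],M(\la))$. Then
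$\varphi(J^j)\subset J^{j+1}$ and $\varphi^\vee(J_{j+1})\subset J_j$ for all $j$.
\end{lemma}

\begin{proof}
Take $n\ge k+d_0$, so that $\cF_n$ kills no non-zero subquotient of the two
modules. Twist the Hodge module of $M(\mu)[k]$ by a one-dimensional Hodge
structure so that its weight is one less than the weight for $M(\la)$. The first
claim follows from Eq.~\eqref{eq:JW} and Lemma~\ref{le:pos}(i). The second is
its transpose.
\end{proof}

\section{A sign rule}\label{sec:sign}

\begin{propo}\label{pr:sign}
Let $k\ge1$ and $U=H^0(\gr^1M(\la))_{\mu,k}$. Assume that $U\ne0$ and that
$H^0(J^1M(\la))_{\mu,k}\to U$ is surjective. Then $p(\mu)=-p(\la)$.
\end{propo}

\begin{proof}
Let $N=\nu(\la)$. We compute an endomorphism of $J^NM(\la)$ in two ways.

\emph{Step 1: homomorphisms.} By Eq.~\eqref{eq:JW}, $\cF_k(\gr^1M(\la))$ is
pure, hence semisimple. For a semisimple perverse sheaf the map
$H^0i^!\to H^0i^*$ is bijective. So $U\to H_0(\gr^1M(\la))_{\mu,k}$ is bijective,
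which means that the symmetric form $g_1$ is nondegenerate on $U$. Choose an
orthonormal basis of $U$. By assumption it lifts to homomorphisms
$\varphi_a:M(\mu)[k]\to J^1M(\la)$, $1\le a\le r$. Let $\psi_a=\varphi_a^\vee$.
With bars denoting the induced maps to $\gr^1M(\la)$ and from
$\gr_1M^\vee(\la)$, we have
\begin{equation}\label{eq:norm}
 \bar\psi_a\,g_1\,\bar\varphi_b=\delta_{ab}\,\Sh_\mu\bmod h.
\end{equation}
By Lemma~\ref{le:shift} we can define endomorphisms of $\gr^NM(\la)=J^NM(\la)$ by
\[
 T_a=\gr\varphi_a\circ g_{N-1}^{-1}\circ\gr\psi_a\circ g_N,
 \qquad T=\sum_aT_a.
\]

\emph{Step 2: the eigenvalues of $T$ are non-negative reals.} Take $n\ge k+d_0$.
Let $\cA$ and $\cG$ be the restrictions of $\cF_n(M(\mu)[k]^{\oplus r})$ and
$\cF_n(\gr^1M(\la))$ to $P_n\setminus P_{n,k+1}$. On this open set $\Sh_\mu$ is
invertible. By Eq.~\eqref{eq:norm}, $\bar\varphi=(\bar\varphi_a)$ embeds $\cA$
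in $\cG$, and $\bar\psi g_1$ is a projection onto $\cA$. We claim that it is a
self-adjoint endomorphism of the Hodge module $\cG$.

The projection vanishes on all summands of $\cG$ whose strict support is not
$P_{n,k}$. So it suffices to check the claim near the points
$x^k\prod_a(x-x_a)$ with distinct $x_a\ne0$. There $\cF_n$ is the product of
$\cF_k$ with a constant sheaf. On the summand with strict support $P_{n,k}$, our
projection is $\pr_\mu$ acting on the factor $\cF_k$. This locally defined
operator comes from an idempotent of the generic local system of $M(\la)$ which
is diagonal in the monomial basis. It is therefore a self-adjoint Hodge
endomorphism, see (H1). This proves the claim.

Lemma~\ref{le:pos}(ii) now shows that $\cF_n(T)$ has non-negative real
eigenvalues. By Prop.~\ref{pr:F}(3), so does $T$.

\emph{Step 3: $\nu(\mu)\ge N$.} Apply Lemma~\ref{le:shift} to $\varphi_a^*$,
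using Lemma~\ref{le:dual}. We find that $\varphi_a^*$ kills
$J^{\nu(\mu)}M(\la^\#)$. Hence the image of $\varphi_a$ lies in
$J^{N+1-\nu(\mu)}M(\la)$. It does not lie in $J^2M(\la)$, so $\nu(\mu)\ge N$.

\emph{Step 4: the Schur relations.} Lift $\varphi_a,\psi_a$ to graded
$\OO$-linear maps $\varphi,\psi$ between the lattices. Let $v$ be the generator
of $M_\OO(\mu)[k]$, and $v'$ the coordinate in degree $k$ on
$M^\vee_\OO(\mu)[k]$. For $w\in M^\vee_\OO(\la)$ and $b\in A$, both
$b\varphi v-\varphi bv$ and $v'(\psi bw-b\psi w)$ are divisible by $h$. Hence
\[
 \sum_i v'(\psi b^iw-b^i\psi w)\,(b_i\varphi v-\varphi b_iv)\equiv0\bmod h^2.
\]
We expand the product. The two mixed terms factor through graded $A$-linear maps
between $M_\KK(\la)$ and $M_\KK(\mu)[k]$, so they vanish. By Eq.~\eqref{eq:Schur}
the other two terms are
\[
 c_\la\,v'(\psi\,\Sh_\la\Theta_\la\varphi v)\,\Sh_\la^{-1}w
 \qquad\text{and}\qquad c_\mu\,\varphi\,\Sh_\mu^{-1}\psi w.
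\]
By Eq.~\eqref{eq:norm}, $v'(\psi\,\Sh_\la\Theta_\la\varphi v)\equiv h\bmod h^2$.
Since $c_\la\Sh_\la^{-1}$ is integral, we obtain
\begin{equation}\label{eq:key}
 c_\mu\,\varphi\,\Sh_\mu^{-1}\psi w\equiv-h\,c_\la\Sh_\la^{-1}w\bmod h^2.
\end{equation}

Let $u$ generate $M_\OO(\la)_{d_0}$, and put $w=h^{-N}\Sh_\la u$. By
Lemma~\ref{le:shift} there are $u_1\in M_\OO(\mu)[k]$ and
$w_1\in M^\vee_\OO(\mu)[k]$ with $\Sh_\mu u_1=h^{N-1}(\psi w+hw_1)$. By
definition, $T_au\equiv\varphi u_1\bmod h$. The left side of Eq.~\eqref{eq:key} is
\[
 c_\mu h^{1-N}\varphi u_1-h\,\varphi\,c_\mu\Sh_\mu^{-1}w_1.
\]
Modulo $h$, the map $\varphi\,c_\mu\Sh_\mu^{-1}$ is a graded homomorphism
$M^\vee(\mu)[k]\to M(\la)$. It vanishes, because its source is generated in
degree $k+d_0>d_0$. Therefore
\[
 h^{-N}c_\mu\,\varphi u_1\equiv-h^{-N}c_\la\,u\not\equiv0\bmod h.
\]
Together with Step~3 this gives $\nu(\mu)=N$, and
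$T_au=-(c_\la/c_\mu)(0)\,u$ in $M(\la)$. So $-r(c_\la/c_\mu)(0)$ is a non-zero
eigenvalue of $T$. By Step~2 it is positive.
\end{proof}

\begin{theor}\label{th:sign}
Let $\la,\mu$ be weights and $j,k\ge0$.
\begin{enumerate}
\item If $\mu$ occurs in $H_j(L(\la))$ or $H^j(L(\la))$, then
$p(\mu)=(-1)^jp(\la)$.
\item If a shift of $L(\mu)$ is a composition factor of $\gr^jM(\la)$, then
$p(\mu)=(-1)^jp(\la)$.
\item If $\mu$ occurs in $H_j(J^kM(\la))$, then $p(\mu)=(-1)^{j+k}p(\la)$.
\end{enumerate}
\end{theor}

\begin{proof}
We prove (1) in degree $n$ and (2) for the shift $[n]$, for all weights, by
induction on $n$. The case $n=0$ is clear. Let $n\ge1$, and fix $\la$ and $\mu$.
Call an integer $a$ \emph{wrong} if $p(\mu)\ne(-1)^ap(\la)$. Put
\[
 \Delta^j=\pr_\mu\cF_n(J^jM(\la)),\qquad \cG_j=\Delta^j/\Delta^{j+1}.
\]
By Eq.~\eqref{eq:JW}, $\cG_j$ is pure of weight $w-j$. By (H3), $H^b(i^*\cG_j)$
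and $H^b(i^!\cG_j)$ are pure of weight $w-j+b$.

Let $j\ge1$. Since $\cG_j$ is semisimple, it is the direct sum of the sheaves
$\pr_\mu\cF_n(L(\kappa)[d])$, where $L(\kappa)[d]$ runs through the composition
factors of $\gr^jM(\la)$ with $1\le d\le n$. Those with $d=n$ add up to a
skyscraper sheaf $\cS_j$. Let $\cS_j=0$ for $j\le0$. For the other summands, the
induction hypothesis and Prop.~\ref{pr:F}(1) show that the stalk and the costalk
vanish in degree $b$ whenever $j-b$ is wrong. Consequently, for wrong $a$,
\begin{equation}\label{eq:wrong}
 \gr^W_{w-a}H^b(i^*\cG_j)=\gr^W_{w-a}H^b(i^!\cG_j)=
 \begin{cases}\cS_a&\text{if $j=a$ and $b=0$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Hence $\gr^W_{w-a}H^b(i^*\Delta^1)$ is $\cS_a$ for $b=0$, and is zero for
$b\ne0$. On the other hand $i^*\Delta^0=0$, so
\begin{equation}\label{eq:stalk}
 H^b(i^*\Delta^1)\simeq H^{b-1}(i^*\cG_0),
\end{equation}
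which is pure of weight $w+b-1$. Thus $\cS_a=0$ for all wrong $a\ne1$.

Suppose that $1$ is wrong and $\cS_1\ne0$. By Eq.~\eqref{eq:wrong},
$H^1(i^!\Delta^2)$ has no part of weight $w-1$. So
$H^0(i^!\Delta^1)\to H^0(i^!\cG_1)=\cS_1$ is surjective. Then
Prop.~\ref{pr:sign} applies with $k=n$ and says that $1$ is not wrong. This
contradiction shows that $\cS_a=0$ for all wrong $a$, which is (2). Now
Eq.~\eqref{eq:stalk} gives $H^{-j}(i^*\cG_0)=0$ for wrong $j$, which is (1).

Claim (3) is clear for $k=0$ and in degree $0$. For $k,n\ge1$ we have
$H^b(i^*\Delta^k)\simeq H^{b-1}(i^*(\Delta^0/\Delta^k))$. By (H3), the left side
has weights $\le w-k+b$ and the right side has weights $\ge w-k+b$. So it is
pure of this weight. Comparing with the weight of $H^b(i^*\Delta^{k+1})$, we see
that $H^b(i^*\Delta^k)$ embeds in $H^b(i^*\cG_k)$. Hence (3) follows from (1)
and (2).
\end{proof}

\section{The Yoneda algebra}\label{sec:Yoneda}

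We say that $X\in\cC$ has \emph{left parity} $p$ if $p(\mu)=(-1)^jp$ for all
$\mu$ occurring in $H_j(X)$. \emph{Right parity} is defined in the same way with
$H^j(X)$.

\begin{lemma}\label{le:ss}
Let $X$ have left parity $p$ and $Y$ right parity $p'$. Then
$\Ext^j_\cC(X,Y)=0$ unless $p'=(-1)^jp$. Moreover, $\Ext^*_\cC(X,Y)$ has a
filtration, finite in each degree, with subquotients
\[
 \bigoplus_\mu\Ext^*_\cC(X,M^\vee(\mu)[d])\ot\Ext^*_\cC(M(\mu)[d],Y),
 \qquad d\in\ZZ.
\]
It is compatible with Yoneda products in both arguments.
\end{lemma}

\begin{proof}
Let $P$ be a projective module. It is free over $B$. Filter it by the submodules
generated in degrees $\le d$. This filtration is functorial, and its $d$-th
subquotient is the Verma module generated by $H_0(P)_d$. Apply this to a
projective resolution of $X$, and take homomorphisms into an injective
resolution of $Y$. We obtain a spectral sequence, natural for morphisms in the
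derived category, whose first page is as displayed. This page is concentrated in
the total degrees $j$ with $p'=(-1)^jp$. Hence the sequence degenerates.
\end{proof}

By Thm.~\ref{th:sign}(1), $L(\la)$ has parity $p(\la)$ on both sides. We draw
three conclusions from Lemma~\ref{le:ss}.
\begin{itemize}
\item $Z$ is concentrated in even degrees, so it acts centrally.
\item If $\Ext^1_D(L(\la),L(\mu))\ne0$, then $p(\mu)=-p(\la)$. Hence $\nu$ is
constant on blocks, and all $\gr^jM(\la)$ are semisimple.
\item The map $\Ext_D^*(\CC,\CC)\to\Ext^*_D(\CC,M^\vee(\one))$ is surjective,
since it is so on the subquotients. This is the restriction map
$Z\to H^*(B,\CC)^G$. By duality, $Z\to H^*(B',\CC)^G$ is surjective as well.
\end{itemize}

Fix a block of $D$, and let $N$ be the value of $\nu$ on it. Choose signs
$\epsilon_\la=\pm1$ such that $\epsilon_\la p(\la)$ is constant on the block.
Let $L$ be the direct sum of its simple modules, and $\cE=\Ext^*_D(L,L)$. Let
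$e_\la\in D$ be orthogonal primitive idempotents of degree $0$ such that
$De_\la$ is the projective cover of $L(\la)$ in $\cC$. Let $\Lambda=eDe$ with
$e=\sum e_\la$ be the basic algebra of the block, and $\gr\Lambda$ the graded
algebra of its radical filtration. We also write $e_\la$ for the idempotents in
$\cE^0$.

\begin{propo}\label{pr:Koszul}
The algebra $\cE$ is Koszul, with quadratic dual $\gr\Lambda$. All its graded
simple modules have projective dimension $2N$, and $\rad^{2N}\Lambda$ is the
socle of $\Lambda$. The Hilbert series $H(v)$ of each $e_\la\cE e_{\la'}$
satisfies $H(v^{-1})=v^{2N}H(v)$.
\end{propo}

\begin{proof}
Let $J^k=J^kM(\mu)$. By Thm.~\ref{th:sign} and Lemma~\ref{le:ss}, the groups
$\Ext^*_D(J^k,L(\la))$ and $\Ext^*_D(J^{k+1},L(\la))$ live in degrees of opposite
parity. So we have exact sequences
\[
 0\to\Ext^{*-1}_D(J^{k+1},L)\to\Ext^*_D(J^k/J^{k+1},L)\to\Ext_D^*(J^k,L)\to0.
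\]
The middle term is a projective $\cE$-module. Splicing gives a linear projective
resolution of $\Ext^*_D(M(\mu),L)$. The same holds on the other side for
$\Ext^*_D(L,M^\vee(\mu))$.

Regard $\cE$ as a category with objects $L(\la)[d]$. Lemma~\ref{le:ss} filters
the regular bimodule by tensor products of the modules just resolved. Use this
filtration to compute $\cE^0\ot^L_\cE\cE\ot^L_\cE\cE^0$; it is finite in each
internal degree. In the first page of the resulting spectral sequence,
homological degree and internal degree agree. So the sequence degenerates, $\cE$
is Koszul, and the Hilbert matrix of its quadratic dual $\cE^!$ is
\[
 C_{\la\la'}(v)=\sum_\mu m_{\mu\la}(v)\,m_{\mu\la'}(v),\qquad
 m_{\mu\la}(v)=\sum_k[\gr^kM(\mu):L(\la)]\,v^k,
\]
where multiplicities are counted without the grading. By Brauer reciprocity,
$C(1)$ is the Cartan matrix of $\Lambda$. The product
$\Ext^1\ot\Ext^1\to\Ext^2$ is dual to taking the quadratic parts of the
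relations of $\Lambda$. Hence $\cE^!$ maps onto $\gr\Lambda$, and the map is
bijective by dimension.

The module $\gr^NM(\mu)$ is the simple socle of $M(\mu)$. Its highest component
is the line $M(\mu)_{d_0}$, which determines $\mu$. So each simple module of the
block is the socle of exactly one Verma module. Thus $C(v)$ has degree $2N$, with
the identity matrix as leading coefficient. This gives the projective
dimensions. It also gives the socle, since $\Lambda$ is symmetric.

Write $L(\la)^*=L(\la^*)$. Duality preserves the symmetric matrix $C$, since it
is the Hilbert matrix of $\gr\Lambda$. By Lemma~\ref{le:dual},
$m_{\mu^\#\la^*}(v)=v^Nm_{\mu\la}(v^{-1})$. Hence $C(v)=v^{2N}C(v^{-1})$. The
Hilbert matrix of $\cE$ is $C(-v)^{-1}$, and the last claim follows.
\end{proof}

\begin{propo}\label{pr:fg}
There are $\ZZ^I$-homogeneous classes $z_\beta\in Z$ of positive cohomological
degree, indexed by all roots $\beta$, with these properties.
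\begin{enumerate}
\item For $\beta>0$ we have $z_\beta\in\Ext^*_\cC(\CC,\CC[d])$ with $d>0$. Each
$\Ext_D^*(L,M^\vee(\mu))$ is a finite module over $\CC[z_\beta\mid\beta>0]$.
\item $\cE$ is a finite module over the algebra generated by all $z_\beta$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $\xi_\beta$ be the generator of degree $2$ in the cohomology of the truncated
polynomial algebra $\CC[F_\beta]$. If $\beta$ is simple, then $\CC[F_\beta]$ is a
retract of $B$. So a power of $\xi_\beta$ extends to a $G$-invariant class on $B$,
and then to $D$, because $Z\to H^*(B,\CC)^G$ is onto. Apply this to the doubles
$D'$ in (R1). For each $\beta>0$ we obtain a $\ZZ^I$-homogeneous class $z_\beta$
whose restriction to $\CC[F_\beta]$ is a positive power of $\xi_\beta$.

Filter the bar complex of $B$ by the sum of the exponents, as in (R2). Consider
its part of degree $c\beta_k$. By (R1), every way of writing $c\beta_k$ as a sum
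of positive roots, other than the obvious one, involves some $\beta_j$ with
$j<k$. So the lowest step of the filtration is the bar complex of
$\CC[F_{\beta_k}]$. Hence the leading term of $z_{\beta_k}|_B$ in
$H^*(\gr B,\CC)$ is a power of $\xi_{\beta_k}$.

These powers generate a noetherian subalgebra over which $H^*(\gr B,\CC)$ is
finite \cite[Thm.\,4.1]{MPSW}. Moreover, $\gr H^*(B,\CC)$ is a subquotient of
this module. Therefore $H^*(B,\CC)$ is finite over the $z_\beta$. So is
$H^*(B,X)$ for each finite-dimensional $X$, by induction on the length. Since
$BG$ is a Hopf subalgebra and $\Ext_D^*(L,M^\vee(\mu))=\Ext^*_{BG}(L,\mu)$, we
get (1).

The same argument for $B'$ gives classes $z_{-\beta}$ over which all
$\Ext^*_D(M(\mu),L)$ are finite. Now use the filtration of Lemma~\ref{le:ss} on
$\cE$. Let $z_\beta$ act through the first argument and $z_{-\beta}$ through the
second. On the associated graded space they act by $z_\beta\ot1$ and
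$1\ot z_{-\beta}$. This space is therefore finitely generated, and (2) follows.
\end{proof}

\begin{theor}\label{th:supp}
For each block, $\cE$ is a prime ring and a Cohen--Macaulay $Z$-module of
dimension $2N$. Its center is a normal domain with rational singularities. The
support variety of $L(\la)$ is irreducible of dimension $2\nu(\la)$, and depends
only on the block of $\la$.
\end{theor}

\begin{proof}
By Prop.~\ref{pr:fg}, $\cE$ is finite over a central graded polynomial subring
$Z_0$. By Prop.~\ref{pr:Koszul} it has global dimension $2N$. Hence
$\dim Z_0\le2N$, since the Krull dimension of a noetherian PI ring is bounded by
its global dimension \cite{GS}.

Let $\bar\cE$ be the quotient of $\cE$ by a maximal regular sequence of
homogeneous elements of positive degree in $Z_0$, of length $s$. It has
projective dimension $s$ and contains a graded simple submodule $S$. If $s<2N$,
then $\bar\cE/S$ has projective dimension $2N+1$, which is impossible. So
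$s=\dim Z_0=2N$, and $\cE$ is free over $Z_0$.

Every simple $\cE$-module has finite length over $Z_0$. Its projective dimension
over $\cE$ is therefore at least $2N$, hence equal to $2N$. Thus
Thm.~\ref{th:BH} applies. A central idempotent of $\cE$ has degree $0$ and
commutes with $\cE^1$. It is trivial because the block is connected. So $\cE$ is
prime.

In a prime ring, non-zero central elements are regular. Hence $\cE$ and
$e_\la\cE e_\la$ have the same annihilator in $Z$, and this ideal is prime.
\end{proof}

\section{The cohomology ring}\label{sec:coh}

\emph{From now on we consider the principal block.} Then $N=\nu(\one)$ and
$Z=e_\one\cE e_\one$. Let $Z(\cE)$ be the center of $\cE$. The composite
$Z\to Z(\cE)\to e_\one\cE e_\one$ is the identity, and the second map is injective
since $\cE$ is prime. Hence $Z=Z(\cE)$. Let $Q$ be its field of fractions. The
central simple algebra $\cE_Q=\cE\ot_ZQ$ has the corner $Q$, so it is a matrix
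algebra. Let $\tr$ be its matrix trace and $r_\la=\tr e_\la$. Then
$e_\la\cE e_{\la'}$ has rank $r_\la r_{\la'}$ over $Z$.

Define
\[
 \Phi_{\la\mu}(s,x)=\sum_{j,d}\dim H_j(L(\la))_{\mu,d}\;e^{-js-dx}.
\]
By Prop.~\ref{pr:fg}(1), this is a Laurent polynomial in $e^{-s},e^{-x}$ divided
by factors $1-e^{-js-dx}$ with $j,d>0$.

\begin{lemma}\label{le:mult}
There are numbers $\kappa_\mu$ such that
$\lim_{x\to0}x^N\Phi_{\la\mu}(0,x)=r_\la\kappa_\mu$ for all $\la,\mu$.
\end{lemma}

\begin{proof}
Let $H_{\la\la'}(s,x)=\sum_{j,d}\dim\Ext^j_\cC(L(\la),L(\la')[d])\,e^{-js-dx}$.
For $s>0$ and $x$ purely imaginary, Lemma~\ref{le:ss} gives
\[
 H_{\la\la'}(s,x)=\sum_\mu\Phi_{\la\mu}(s,x)\,\overline{\Phi_{\la'\mu}(s,x)}.
\]
A bigraded $Z$-module contains a free bigraded submodule of the same rank, with a
quotient of smaller dimension. Therefore, as $u\to0^+$,
\[
 H_{\la\la'}(us,ux)=r_\la r_{\la'}H_{\one\one}(us,ux)+O(u^{1-2N}),
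\]
and $H_{\one\one}(us,ux)=O(u^{-2N})$. It follows that $u^N\Phi_{\la\mu}(us,ux)$
is bounded. It also follows that $u^N\sum_\la a_\la\Phi_{\la\mu}(us,ux)$ tends to
$0$ for all real $a_\la$ with $\sum_\la a_\la r_\la=0$.

The coefficients of the Laurent expansion of $\Phi_{\la\mu}(us,ux)$ in $u$ are
rational functions of $(s,x)$. They are regular at the points just considered,
which are Zariski dense, and also at $(0,1)$. So both conclusions hold at
$(s,x)=(0,1)$. This is the claim.
\end{proof}

\begin{propo}\label{pr:Pf}
The number $\varpi=\sum_\la\epsilon_\la r_\la\,t_0(\tau_0^Ne_\la)$ is not zero.
\end{propo}

\begin{proof}
Let $\delta_\mu=(h^N/c_\mu)(0)$, which is non-zero by Lemma~\ref{le:Schur}. Let
$m_{\mu\la}^d$ be the multiplicity of $L(\la)[d]$ in $M(\mu)$. Lift $e_\la$ to an
idempotent $\tilde e\in A$ of degree $0$. On the lattice $A\tilde e$, the
endomorphism $\tau$ of Lemma~\ref{le:Cas} is right multiplication by an element
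$\tilde\tau\in\tilde eA\tilde e$ which lifts $\tau_0e_\la$. By naturality,
$\tilde\tau$ acts by $-hd$ on $\tilde eM_\OO(\mu)_d$, which has rank
$m^d_{\mu\la}$. So Eq.~\eqref{eq:t} gives
\[
 t(\tilde\tau^k\tilde e)=h^{k-N}
 \Big(\sum_{\mu,d}\delta_\mu m^d_{\mu\la}(-d)^k+O(h)\Big).
\]
The left side lies in $\OO$. Hence the inner sum vanishes for $k<N$, and it
equals $t_0(\tau_0^Ne_\la)$ for $k=N$. In other words,
\begin{equation}\label{eq:moments}
 \sum_{\mu,d}\delta_\mu m^d_{\mu\la}e^{-dx}
 =t_0(\tau_0^Ne_\la)\,\frac{x^N}{N!}+O(x^{N+1}).
\end{equation}

The character of $L(\la)$ is the product of the character of $B$ with the Euler
characteristic of $H_*(L(\la))$. By Thm.~\ref{th:sign}(1), the inverse of the
matrix $\big(\sum_dm^d_{\mu\la}e^{-dx}\big)$ therefore has the entries
$\epsilon_\la\epsilon_\mu\Phi_{\la\mu}(0,x)$. Multiply Eq.~\eqref{eq:moments} by
this inverse and let $x\to0$. By Lemma~\ref{le:mult} we get
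$\delta_\mu=\epsilon_\mu\kappa_\mu\varpi/N!$. Thus $\varpi\ne0$.
\end{proof}

\begin{propo}\label{pr:Poisson}
The ring $Z$ has a Poisson bracket of degree $-2$ whose bivector $\pi$ satisfies
$\pi^N\ne0$ in $\bigwedge^{2N}_Q\Der Q$.
\end{propo}

\begin{proof}
Since $\cE$ is Koszul, its Hochschild cohomology, with the cup product, is
computed by the differential graded algebra
\[
 \mathsf C^j=\bigoplus_{\la,\mu}e_\la(\gr_j\Lambda)e_\mu\ot e_\la\cE e_\mu,
 \qquad dc=\omega c-(-1)^jc\,\omega,
\]
see \cite{BGSS}. Here $\omega=\sum_aa\ot x_a$ for dual bases $(a)$ of
$\gr_1\Lambda$ and $(x_a)$ of $\cE^1$, and the order of multiplication in $\cE$
is chosen to match the one in $\Lambda$. The internal degree of
$\gr_j\Lambda\ot\cE^k$ is $k-j$.

The element $\tau_0e\in\rad\Lambda$ is central. It lies in $\rad^2\Lambda$,
because simple modules have no self-extensions. Its class
$\bar\tau\in\gr_2\Lambda$ is central, so it defines
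$f=\sum_\la\bar\tau e_\la\ot e_\la\in\HH^2(\cE)$, of internal degree $-2$. The
obstruction to extending $f$ to a deformation of second order lies in the part
of internal degree $-4$ of $\HH^3(\cE)$, which is zero. Hence, for a cocycle
representing $f$, the formula $\{y,y'\}=f(y,y')-f(y',y)$ def\/ines a Poisson
bracket of degree $-2$ on the center $Z$.

Define a $Z$-linear map $\ell:\mathsf C^{2N}\to Q$ by
\[
 \ell(a\ot y)=\epsilon_\la\,t_0(a)\tr(y)
 \qquad\text{for $a\in e_\la(\rad^{2N}\Lambda)e_\mu$.}
\]
It vanishes if $\la\ne\mu$. For $c=b\ot y$ with
$b\in e_\la(\gr_{2N-1}\Lambda)e_\mu$ we get
\[
 \ell(dc)=\sum_{a\in e_\mu(\gr_1\Lambda)e_\la}
 (\epsilon_\mu+\epsilon_\la)\,t_0(ab)\tr(x_ay)=0,
\]
since arrows join weights of opposite signs. So $\ell$ is defined on
$\HH^{2N}(\cE)$, and $\ell(f^N)=\varpi$. By Prop.~\ref{pr:Pf}, $f^N$ is not a
$Z$-torsion element.

Localization, Morita invariance, and the Hochschild--Kostant--Rosenberg theorem
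give isomorphisms of algebras
\[
 \HH^*(\cE)\ot_ZQ\simeq\HH^*(\cE_Q)\simeq\HH^*(Q)\simeq
 {\textstyle\bigwedge^*_Q}\Der Q.
\]
They send $f$ to a non-zero constant multiple of $\pi$. Hence $\pi^N\ne0$.
\end{proof}

\begin{theor}\label{th:main}
Let $D$ be the Drinfel'd double of $B\#\CC\Gamma$, where $\Gamma$ is a finite
abelian group and $B$ is a finite-dimensional complex Nichols algebra over
$\Gamma$.
\begin{enumerate}
\item $H^*(D,\CC)$ is concentrated in even degrees. It is a finitely generated
normal Gorenstein domain with rational singularities, of dimension
\[
 2\nu(\one)=2\,\big|\{\beta>0\mid \rho(\beta)\text{ is a power of }
 \chi(\beta,\beta)\text{ other than }1\}\big|.
\]
\item $\cX=\Spec H^*(D,\CC)$ is a conical symplectic singularity. Its symplectic
form has degree $2$.
\item The Yoneda algebra of the principal block is a noncommutative crepant
resolution of $\cX$.
\end{enumerate}
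\end{theor}

\begin{proof}
We have seen that $Z$ is even and equal to $Z(\cE)$. By Prop.~\ref{pr:fg}, $Z$ is
finitely generated. By Thm.~\ref{th:supp}, it is a Cohen--Macaulay normal domain
of dimension $2N$ with rational singularities. By Prop.~\ref{pr:Koszul}, its
Hilbert series satisfies $H(v^{-1})=v^{2N}H(v)$. So $Z$ is Gorenstein by
Stanley's theorem \cite[Thm.\,4.4]{St}, and its canonical module is generated by
a top form $\eta$ of degree $2N$. This proves (1).

The pairing of $\eta$ with $\pi^N$ is a regular function on the smooth locus of
$\cX$. By normality it lies in $Z$. It has degree $0$, and it is non-zero by
Prop.~\ref{pr:Poisson}. Hence it is a non-zero constant, and $\pi$ is
nondegenerate at all smooth points. Its inverse is a symplectic form of degree
$2$. Together with (1) this proves (2).

Since $Z$ is normal, $\tr(\cE)\subset Z$. The trace form gives an injective graded
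map $\cE\to\Hom_Z(\cE,Z)$. As $\cE$ is maximal Cohen--Macaulay, the Hilbert series
of the target is $v^{-2N}H_\cE(v^{-1})$. By Prop.~\ref{pr:Koszul} this equals
$H_\cE(v)$, so the map is bijective. Hence $\cE$ has unit discriminant, and is a
maximal order, at every prime of height one. The inclusion
$\cE\subset\End_Z(\cE e_\one)$ of reflexive orders in $\cE_Q$ is therefore an
equality. This proves (3).
\end{proof}

\begin{corol}
If $H^*(D,\CC)$ is generated by $H^2(D,\CC)$, then $\cX$ is a normal nilpotent
orbit closure in a semisimple Lie algebra.
\end{corol}

\begin{proof}
After halving the grading, the generators and the symplectic form have degree
$1$. By Namikawa \cite{Na2}, a conical symplectic singularity generated in degree
$1$ is a normal nilpotent orbit closure or a symplectic vector space. In the
second case the form would have degree $2$.
\end{proof}

\section{Quantum groups and supergroups}\label{sec:Uq}

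We make Thms.~\ref{th:supp} and \ref{th:main} explicit in two families.

\begin{examp}
Let $\mathfrak g$ be a semisimple Lie algebra with symmetrized Cartan matrix
$(d_ic_{ij})$. Let $q$ be a root of $1$ with $q^{2k}\ne1$ for
$1\le k\le\max_id_i$, and let $\chi(\al_i,\al_j)=q^{d_ic_{ij}}$, as in
\cite[Sect.\,8]{HY}. The roots of $\chi$ are those of $\mathfrak g$. Let
$\varrho$ be the half sum of the positive roots. Suppose that
$\la(K_\beta L_\beta^{-1})=q^{2(\bar\la,\beta)}$ for an integral weight
$\bar\la$. Then the support variety of $L(\la)$ is irreducible, and its dimension
is the number of roots $\beta$, positive or negative, for which
$\langle\bar\la+\varrho,\beta^\vee\rangle$ is not divisible by the order of
$q^{(\beta,\beta)}$. This agrees with the dimensions in \cite{GK}, \cite{BNPP} and
\cite{DNP}, and it also holds for even orders and for bad primes.
\end{examp}

\begin{examp}
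Let $\chi$ be of super type, with the standard diagram of $\mathfrak{sl}(m|n)$.
Assume that its parameter $q$ has order at least $\max\{m,n,3\}$. The vertex
labels are $q$ ($m-1$ times), $-1$, and $q^{-1}$ ($n-1$ times). All even positive
roots contribute to $\nu(\one)$. The odd positive roots have
$\chi(\beta,\beta)=-1$ and $\rho(\beta)=-q^{a-b}$, where $0\le a<m$ and
$0\le b<n$. Such a root contributes if and only if $a=b$. So $\cX$ is a symplectic
singularity of dimension $m(m-1)+n(n-1)+2\min\{m,n\}$.
\end{examp}

\section{Appendix}

We use Saito's mixed Hodge modules \cite{Sa} with complex coefficients, in the
form explained in \cite{DV}. Hermitian duality is denoted by $(\cdot)^{\mathsf h}$.
We need the following facts.
\begin{enumerate}
\item[(H1)] A local system with finite monodromy and an invariant Hermitian metric
defines a polarized Hodge module on its intermediate extension. Pure modules have
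semisimple underlying perverse sheaves, and their decomposition by strict support
is orthogonal. If $a$ is a morphism of polarized modules of equal weight and
$a^\dagger$ is its adjoint, then $aa^\dagger$ has non-negative real eigenvalues.
The extension functors across a divisor, and the forms in (H4), are functorial and
local in the analytic topology.
\item[(H2)] For mixed Hodge modules $\cA,\cG$, the space $\mathsf H$ of morphisms of
the underlying perverse sheaves is a mixed Hodge structure, functorially. The
evaluation $\mathsf H\ot\cA\to\cG$ is a morphism of mixed Hodge modules. If $\cA$
and $\cG$ are pure of weights $a$ and $b$, then $\mathsf H$ is pure of weight
$b-a$.
\item[(H3)] Let $\cG$ be a pure module of weight $w$ on $P_n$, constructible for a
stratification which is stable under scaling the roots. Then $H^b(i^*\cG)$ and
$H^b(i^!\cG)$ are pure of weight $w+b$. Indeed, they agree with $H^b(P_n,\cG)$ and
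$H^b_c(P_n,\cG)$ respectively, and the usual weight estimates go in opposite
directions.
\item[(H4)] Let $\cI$ be polarized of weight $w$ on $P^\circ_{n,k}$. The maps in
Prop.~\ref{pr:F}(4) define Jantzen filtrations and isomorphisms $g_j$ as in
Sect.~\ref{sec:Verma}. Then $J^j\iota_{k!}\cI=W_{w-j}$ and
$J_j\iota_{k*}\cI=W_{w+j}$ \cite{BB}. The polarization identifies $\iota_{k*}\cI$
with $(\iota_{k!}\cI)^{\mathsf h}$, up to a twist. With this identification,
$\gamma^jg_j$ is a polarization of $\gr^j\iota_{k!}\cI$. This is
\cite[Thm.\,1.2]{DV}, in the general form for principal divisors proved there. The
constant $\gamma=\pm2\pi\sqrt{-1}$ converts $h$ into the exponent $s$ of $f_k^s$.
\end{enumerate}

Let $\cI$ be polarized of weight $w$ on $P^\circ_{n,0}$, and put
$\Delta=\iota_{0!}\cI$ and $\nabla=\iota_{0*}\cI$. Let $k\ge1$, and let $\cA$ be
pure of weight $w-1$ on $P^\circ_{n,k}$. Let $\varphi:\iota_{k!}\cA\to\Delta$ and
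$\psi:\nabla\to\iota_{k*}\cA$ be morphisms of perverse sheaves. The quotient
$\Delta/W_{w-1}\Delta$ has no subobject supported on $P_{n,1}$. Hence, over
$P_n\setminus P_{n,k+1}$, $\varphi$ induces a map
$\bar\varphi:\cA\to\gr^W_{w-1}\Delta$. Dually, $\psi$ induces
$\bar\psi:\gr^W_{w+1}\nabla\to\cA$.

\begin{lemma}\label{le:pos}
\textup{(i)} The map $\varphi$ preserves the weight filtrations. The map
$\gr\varphi$ depends only on $\bar\varphi$, and it is a morphism of Hodge modules if
$\bar\varphi$ is one.

\textup{(ii)} Assume that $\bar\varphi$ is the inclusion of a Hodge submodule and
that $\bar\psi g_1$ is the orthogonal projection onto it. Then for $j\ge1$ the
endomorphism $\gr\varphi\circ g_{j-1}^{-1}\circ\gr\psi\circ g_j$ of
$\gr^W_{w-j}\Delta$ has non-negative real eigenvalues.
\end{lemma}

\begin{proof}
(i) Let $\mathsf H=\Hom(\iota_{k!}\cA,\Delta)=\Hom(\iota_{k!}\cA,W_{w-1}\Delta)$. It
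has a filtration whose subquotients embed in the spaces
$\Hom(\iota_{k!}\cA,\gr^W_a\Delta)$ with $a\le w-1$. By adjunction and (H2), these
are pure of weight $a-w+1$. Hence $\mathsf H=W_0\mathsf H$, and
$\varphi\mapsto\bar\varphi$ is an embedding of Hodge structures on
$\gr^W_0\mathsf H$. Now apply $\gr^W$ to the evaluation
$\mathsf H\ot\iota_{k!}\cA\to\Delta$.

(ii) Replace each $g_j$ by $\gamma^jg_j$, and $\psi$ by $\gamma^{-1}\psi$. This
changes neither the hypothesis nor the endomorphism. By (H4), $g_1$ now defines a
polarization, which restricts to a polarization of $\cA$. Use it to regard
$\varphi^{\mathsf h}$ as a map $\nabla\to\iota_{k*}\cA$. The hypothesis says that
$\overline{\varphi^{\mathsf h}}=\bar\psi$. By the Hermitian dual of (i),
$\gr\psi=(\gr\varphi)^{\mathsf h}$.

By (i), $a=\gr\varphi:\gr^W_{w-j}\iota_{k!}\cA\to\gr^W_{w-j}\Delta$ is a morphism of
Hodge modules. By (H4), its source and target are polarized by $g_{j-1}$ and $g_j$.
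Thus $a^\dagger=g_{j-1}^{-1}\circ\gr\psi\circ g_j$, and the claim follows from (H1).
\end{proof}

\begin{thebibliography}{MPSW}

\bibitem[AJS]{AJS} H.~H. Andersen, J.~C. Jantzen, W.~Soergel,
\emph{Representations of quantum groups at a $p$th root of unity and of semisimple
groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).

\bibitem[AAPW]{AAPW} N.~Andruskiewitsch, I.~Angiono, J.~Pevtsova, S.~Witherspoon,
\emph{Cohomology rings of finite-dimensional pointed Hopf algebras over abelian
groups}, Res. Math. Sci. 9 (2022).

\bibitem[ABG]{ABG} S.~Arkhipov, R.~Bezrukavnikov, V.~Ginzburg, \emph{Quantum groups,
the loop Grassmannian, and the Springer resolution}, J. Amer. Math. Soc. 17 (2004).

\bibitem[Bea]{Bea} A.~Beauville, \emph{Symplectic singularities}, Invent. Math. 139
(2000).

\bibitem[BB]{BB} A.~Beilinson, J.~Bernstein, \emph{A proof of Jantzen conjectures},
Adv. Soviet Math. 16, Part 1 (1993).

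\bibitem[BNPP]{BNPP} C.~Bendel, D.~Nakano, B.~Parshall, C.~Pillen, \emph{Cohomology
for quantum groups via the geometry of the nullcone}, Mem. Amer. Math. Soc. 229
(2014).

\bibitem[BFS]{BFS} R.~Bezrukavnikov, M.~Finkelberg, V.~Schechtman, \emph{Factorizable
sheaves and quantum groups}, Lecture Notes in Math. 1691, Springer, 1998.

\bibitem[BH]{BH} K.~A. Brown, C.~R. Hajarnavis, \emph{Homologically homogeneous
rings}, Trans. Amer. Math. Soc. 281 (1984).

\bibitem[BGSS]{BGSS} R.-O. Buchweitz, E.~Green, N.~Snashall, \O.~Solberg,
\emph{Multiplicative structures for Koszul algebras}, Q. J. Math. 59 (2008).

\bibitem[CPS]{CPS} E.~Cline, B.~Parshall, L.~Scott, \emph{Abstract Kazhdan--Lusztig
theories}, Tohoku Math. J. 45 (1993).

\bibitem[CDGG]{CDGG} T.~Creutzig, T.~Dimofte, N.~Garner, N.~Geer, \emph{A QFT for
non-semisimple TQFT}, Adv. Theor. Math. Phys. 28 (2024).

\bibitem[DV]{DV} D.~Davis, K.~Vilonen, \emph{Mixed Hodge modules and real groups},
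arXiv:2202.08797.

\bibitem[DNP]{DNP} C.~Drupieski, D.~Nakano, B.~Parshall, \emph{Differentiating the
Weyl generic dimension formula with applications to support varieties}, Adv. Math.
229 (2012).

\bibitem[GK]{GK} V.~Ginzburg, S.~Kumar, \emph{Cohomology of quantum groups at roots
of unity}, Duke Math. J. 69 (1993).

\bibitem[GS]{GS} K.~R. Goodearl, L.~W. Small, \emph{Krull versus global dimension in
Noetherian P.I. rings}, Proc. Amer. Math. Soc. 92 (1984).

\bibitem[H]{H} I.~Heckenberger, \emph{Classification of arithmetic root systems},
Adv. Math. 220 (2009).

\bibitem[HY]{HY} I.~Heckenberger, H.~Yamane, \emph{Drinfel'd doubles and Shapovalov
determinants}, arXiv:0810.1621.

\bibitem[KS]{KS} M.~Kapranov, V.~Schechtman, \emph{Shuffle algebras and perverse
sheaves}, Pure Appl. Math. Q. 16 (2020), arXiv:1904.09325.

\bibitem[KeS]{KeS} S.~Kebekus, C.~Schnell, \emph{Extending holomorphic forms from the
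regular locus of a complex space to a resolution of singularities}, J. Amer. Math.
Soc. 34 (2021).

\bibitem[Ma]{Ma} Z.~Y. Ma, \emph{Weight filtration of Hurwitz spaces and quantum
shuffle algebras}, arXiv:2601.03871.

\bibitem[MPSW]{MPSW} M.~Mastnak, J.~Pevtsova, P.~Schauenburg, S.~Witherspoon,
\emph{Cohomology of finite-dimensional pointed Hopf algebras}, Proc. Lond. Math. Soc.
100 (2010).

\bibitem[Na1]{Na1} Y.~Namikawa, \emph{Extension of 2-forms and symplectic varieties},
J. Reine Angew. Math. 539 (2001).

\bibitem[Na2]{Na2} Y.~Namikawa, \emph{A characterization of nilpotent orbit closures
among symplectic singularities}, Math. Ann. 370 (2018).

\bibitem[OS]{OS} U.~Oberst, H.-J. Schneider, \emph{\"Uber Untergruppen endlicher
algebraischer Gruppen}, Manuscripta Math. 8 (1973).

\bibitem[Ra]{Ra} D.~Radford, \emph{Minimal quasitriangular Hopf algebras}, J. Algebra
157 (1993).

\bibitem[Sa]{Sa} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26
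(1990).

\bibitem[SVdB]{SVdB} J.~T. Stafford, M.~Van den Bergh, \emph{Noncommutative
resolutions and rational singularities}, Michigan Math. J. 57 (2008).

\bibitem[St]{St} R.~Stanley, \emph{Hilbert functions of graded algebras}, Adv. Math.
28 (1978).

\bibitem[VdB]{VdB} M.~Van den Bergh, \emph{Non-commutative crepant resolutions}, The
legacy of Niels Henrik Abel, Springer, 2004.

\bibitem[Vay]{Vay} C.~Vay, \emph{Linkage principle for small quantum groups},
arXiv:2310.00103.

\end{thebibliography}

\end{document}
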